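\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Fb}{\overline{\mathbb{F}}_\ell}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Disc}{Disc}
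\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title[Malle's exponent up to logarithms]{Malle's exponent up to logarithms for groups of odd order and supersolvable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a group of odd order and $k$ a totally real field. We show that the number of Galois $G$-extensions of $k$ with discriminant at most $X$ is $O_{k,G}(X^{C(\log|G|)^{13/2}/|G|})$, with $C$ absolute. For supersolvable $G$ and $k=\Q$ we obtain the exponent $C\log|G|/|G|$. Up to the logarithms these are the exponents conjectured by Malle. The best exponent in the literature for either class, due to Lemke Oliver, has size $|G|^{-1/2}$. The main ingredient is a bound for eigenspaces of $\ell$-torsion in class groups that does not grow with the order of the character. We prove it by showing that a large eigenspace forces exponentially many Hilbert cusp forms to be congruent to a single Eisenstein series.
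\end{abstract}

\maketitle

\section{Introduction}

Given a number field $k$, a nontrivial finite group $G$, and $X\ge1$, put
\[
\mathcal F_k(X;G):=\{K/k\text{ Galois}:\Gal(K/k)\simeq G,\ |\Disc(K)|\le X\}.
\]
Malle \cite{Malle} conjectured that this set has $X^{\frac{p}{(p-1)|G|}+o(1)}$ elements, where $p$ is the smallest prime factor of $|G|$. This is known for nilpotent groups \cite{KM}, but in general even the order of magnitude of the exponent is open. For $|G|\ge5$, Ellenberg and Venkatesh \cite{EV} obtained the exponent $\frac38+\epsilon$, and Lemke Oliver \cite{LO} obtained $4/\sqrt{|G|}$ for all $G$. He observed that the obstacle to any exponent $O(|G|^{-1/2-\delta})$ is already present for $\F_p\rtimes\F_p^\times$, and that removing it requires new information about class groups.

In this paper we determine the exponent up to a power of $\log|G|$ for two large classes of groups, one of which contains $\F_p\rtimes\F_p^\times$. Throughout, $C$ denotes an absolute constant.

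\begin{theorem}\label{thm:odd}
If $k$ is totally real and $G$ has odd order, then
\[
\#\mathcal F_k(X;G)\ll_{k,G}X^{C(\log|G|)^{13/2}/|G|}.
\]
\end{theorem}

\begin{theorem}\label{thm:super}
If $G$ is supersolvable, then
\[
\#\mathcal F_\Q(X;G)\ll_{G}X^{C\log|G|/|G|}.
\]
\end{theorem}

Alberts \cite{Alb2} proved that $\#\mathcal F_k(X;G)\gg X^{1/|G|}$ as $X\to\infty$ for every solvable $G$, so the power of $|G|$ in both exponents is optimal. In particular, the number of Galois number fields of odd degree $n$ grows with exponent $n^{-1+o(1)}$. We also obtain a nearly optimal bound for fields of prime degree that are solvable by radicals.

\begin{corollary}\label{cor:prime}
For a prime $p$, there are $O_p(X^{C\log p/p})$ number fields of degree $p$ with solvable normal closure and discriminant at most $X$ in absolute value.
\end{corollary}

These results follow from a bound that holds for each fixed set of ramified primes. Let $G$ be solvable. For a chief factor $M$ of $G$, let $m(M)$ be its dimension over the field $\mathrm{End}_G(M)$, and set
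\[
\kappa(G):=\sum_{|M|\text{ odd}}m(M)^{11/2}\log|M|+\sum_{|M|\text{ even}}|M|,
\]
where $M$ runs over the factors of a chief series. Call a $G$-extension of a totally real field \emph{scalar at infinity} if, on each chief factor of odd order, the complex conjugations all act as $1$ or all act as $-1$. Totally real extensions and CM extensions always have this property.

\begin{theorem}\label{thm:ram}
Let $k$ be totally real, $G$ solvable, and $\fr$ a squarefree ideal of $k$. The number of Galois $G$-extensions of $k$ that are scalar at infinity and unramified outside $\fr\infty$ is $O_{k,G}(\Nm\fr^{\,C\kappa(G)})$.
\end{theorem}

The arithmetic input is the next theorem. We write $G_{F,S}$ for the Galois group of the maximal extension of $F$ unramified outside $S$, and $\omega$ for the mod $\ell$ cyclotomic character.

\begin{theorem}\label{thm:coh}
Let $F$ be a totally real field of degree $n$ and $\ell$ an odd prime. Let $\chi\colon G_F\to\Fb^\times$ be a totally even or totally odd character of conductor $\ff$ that is not a power of $\omega$. For any finite set $S$ of places containing those dividing $\ell\ff\infty$,
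\[
\dim H^1(G_{F,S},\chi)\le C\Big(\log\big(\Disc(F)\cdot\Nm\ff\cdot\ell^n\big)+|S|\Big).
\]
\end{theorem}

If $L/F$ is the cyclic extension cut out by $\chi$, the same bound therefore holds for the dimension of the $\chi$-eigenspace of $\Cl(L)\otimes\Fb$. The class number bound gives only $O\big(\frac{[L:F]}{\log\ell}\log(\Disc(F)\Nm\ff)\big)$. For $\chi$ of order $\ell-1$ and large conductor, we thus replace a factor $\ell/\log\ell$ by a constant.

\begin{remark}
We do not obtain the exponent $|G|^{-1+o(1)}$ for all groups. The proof of Theorem~\ref{thm:coh} needs $\ell$ to be odd and needs the condition at infinity, and it says nothing about nonabelian chief factors. Nor does Theorem~\ref{thm:coh} improve the known bounds for the whole of $\Cl(L)[\ell]$, for which see \cite{FSW} and its references. For counting fields, one eigenspace at a time is enough.
\end{remark}

The proof is guided by the fact that an Artinian complete intersection of embedding dimension $r$ has length at least $2^r$. Roughly, we show that if $H^1(G_{F,S},\chi)$ has dimension $r$, then about $2^r$ Hilbert cusp forms have residual representation a twist of $\chi\oplus1$. The total number of such forms is polynomial in the discriminant and the level, which bounds $r$.

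The link between class groups and Eisenstein congruences goes back to Ribet \cite{Ribet}. Calegari and Emerton \cite{CE} and Wake and Wang-Erickson \cite{WWE} related the rank of Mazur's Eisenstein Hecke algebra to class groups and cup products, and Wang-Erickson \cite{WE} gave presentations of residually reducible deformation rings with cup products as their quadratic terms. The modularity theorem of Skinner and Wiles \cite{SW} imposes hypotheses on $F$ and $\chi$ that we cannot assume (see also \cite{DT}), and we use no modularity theorem. Instead, we choose Taylor--Wiles primes for which the relevant cup products are generic. The deformation ring then satisfies equations $l+Yc=0$, with $Y$ a matrix of independent variables. The patching method \cite{TW}, in the form given to it by Diamond \cite{Diamond} and Kisin \cite{Kisin09}, produces a component of this system whose multiplicity is at most the number of cusp forms. We bound that multiplicity from below directly.

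\section{Preliminary reductions and passage to characters}

In this section we reduce Theorem~\ref{thm:coh} to a special case, and we explain how characters control arbitrary modules with solvable image. We write $h^i$ for $\dim H^i$ and $G_v$ for the absolute Galois group of $F_v$. We use freely the bound $|\Cl(L)|\le2\pi|\Disc(L)|^{3/4}$, valid for every number field $L$ \cite[Lemma 3.1]{LO}.

Let $r_S(\chi)$ be the dimension of the kernel of $H^1(G_{F,S},\chi)\to\bigoplus_{v\in S}H^1(G_v,\chi)$, and let $\delta_S(\chi)$ be the number of $v\in S$ with $\chi|_{G_v}=1$.

\begin{lemma}\label{lem:basic}
Let $F$ be totally real, $\ell$ odd, $S$ a finite set containing the places dividing $\ell\infty$, and $\chi\colon G_{F,S}\to\Fb^\times$ a character cutting out the field $L$.
\begin{enumerate}[(i)]
\item We have $\sum_{v\in S}h^1(G_v,\chi)\le2|S|$ and $\ell^{r_S(\chi)}\le|\Cl(L)|$.
\item If $\chi\ne1,\omega$, then $h^1(G_{F,S},\chi^{-1}\omega)=r_S(\chi)+\delta_S(\chi)$.
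\end{enumerate}
\end{lemma}
\begin{proof}
By the local Euler characteristic formula, the sum in (i) is at most $[F:\Q]$ plus twice the number of finite places in $S$. Restriction to $L$ is injective, and it takes locally trivial classes to unramified homomorphisms. This proves (i). Part (ii) is the Greenberg--Wiles formula \cite[Theorem 8.7.9]{NSW} with the zero local condition at each $v\in S$.
\end{proof}

Sections \ref{sec:mult}--\ref{sec:def} are devoted to the following statement.

\begin{proposition}\label{prop:main}
In the setting of Theorem~\ref{thm:coh}, put $\fn=4\ell^2\ff$. Suppose that $n$ is even, that $\chi$ is totally odd with $\chi^2\ne1$, that $S$ contains the places dividing $\fn$, and that $\cO_{F,S}$ has class number one. Then
\[
2^{\,r_S(\chi)-2|S|}\le1+|\Cl(F)|\cdot\Disc(F)^{3/2}\cdot\Nm\fn^4.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:coh}, assuming Proposition~\ref{prop:main}]
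By Lemma~\ref{lem:basic}(ii), the result for a totally even $\chi$ follows from that for $\chi^{-1}\omega$. So let $\chi$ be totally odd. Enlarging $S$ can only enlarge $H^1$, and we add the places dividing $6$.

The hypothesis on $\chi$ says that it is nontrivial on $G_{F(\mu_\ell)}$. Suppose $n$ is odd. The hypothesis then persists over $F(\sqrt d)$ for some $d\in\{2,3,6\}$, because a nontrivial character cannot equal three quadratic characters whose product is trivial. Restriction to $F(\sqrt d)$ is injective on $H^1$, and it changes the claimed bound by at most an absolute factor. Hence we may take $n$ even.

If $\chi^2=1$, then Lemma~\ref{lem:basic}(i) suffices, since $|\Disc(L)|=\Disc(F)^2\Nm\ff$. Otherwise, add at most $\log_2|\Cl(F)|$ primes to $S$ to make $\cO_{F,S}$ principal, and combine Proposition~\ref{prop:main} with Lemma~\ref{lem:basic}(i).
\end{proof}

The next lemma is classical. Its proof uses the P\'alfy--Wolf theorem \cite[Theorem 3.5]{MW}: a solvable group with a faithful, completely reducible finite module $E$ has order at most $|E|^{9/4}$.

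\begin{lemma}\label{lem:primitive}
Let $H\le\GL_e(\Fb)$ be finite, solvable, irreducible and primitive, and let $Z$ be its subgroup of scalars. Then $[H:Z]\le e^{13/2}$.
\end{lemma}
\begin{proof}
By Clifford's theorem, every abelian normal subgroup of $H$ lies in $Z$. Let $E=A/Z$ be a maximal abelian normal subgroup of $H/Z$. The commutator pairing $E\times E\to Z$ is nondegenerate on each $H$-stable subgroup, so $E$ is completely reducible. Representatives of $E$ are eigenvectors with distinct characters for the conjugation action of $A$ on $e\times e$ matrices. Hence $|E|\le e^2$.

Solvability and maximality give $C_H(A)=Z$. If $h\in H$ acts trivially on $E$, then $[h,\cdot\,]=[a,\cdot\,]$ on $A$ for some $a\in A$, so $h\in A$. Thus $H/A$ acts faithfully on $E$, and $[H:Z]\le|E|^{13/4}$.
\end{proof}

\begin{lemma}\label{lem:passage}
Let $V$ be an irreducible $m$-dimensional representation of $G_k$ over $\Fb$ with finite solvable image, and suppose $V$ is not a power of $\omega$. There is an extension $F/k$ of degree at most $m^{13/2}$, fixed by every element that acts on $V$ as a scalar, and an embedding $V\hookrightarrow\Ind_{G_F}^{G_k}\chi$, where $\chi$ is a character of $G_F$ that is not a power of $\omega$.
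\end{lemma}
\begin{proof}
Write $V=\Ind_U^{G_k}V_0$ with $V_0$ primitive of dimension $e$. Let $U_0\le U$ be the subgroup acting on $V_0$ by scalars. It contains all elements acting on $V$ by scalars, and its index in $G_k$ is at most $(m/e)e^{13/2}\le m^{13/2}$. Choose a series $U_0\trianglelefteq\dots\trianglelefteq U_t=U$ with cyclic quotients. Let $U_i=G_F$ be the last term on which $V_0$ has a one-dimensional quotient $\chi$. Frobenius reciprocity gives the embedding.

Suppose that $\chi=\omega^j$. If $i<t$, the cyclic group $U_{i+1}/U_i$ has an eigenvector in $\Hom_{U_i}(V_0,\omega^j)$, contradicting the choice of $i$. If $i=t$, then $V=\omega^j\otimes\Ind_U^{G_k}1$, and irreducibility gives $V=\omega^j$, which was excluded.
\end{proof}

\section{Bounds on multiplicities}\label{sec:mult}

This section is pure commutative algebra. Let $\cO$ be the ring of integers of a finite extension of $\Q_\ell$, with uniformizer $\varpi$ and residue field $\F$. Take a power series ring over $\cO$ in finitely many variables, each of weight $-1$, $0$ or $1$. By a \emph{graded ring} we mean its quotient $\cP$ by a proper ideal that contains the homogeneous components of its elements.

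Write $\cP^j$ for the part of weight $j$. Then $\cP^0$ is a complete Noetherian local ring. Its maximal ideal is generated by $\varpi$, the variables of weight $0$, and the products of a variable of weight $1$ with one of weight $-1$. The $\cP^0$-module $\cP^{\pm1}$ is generated by the variables of weight $\pm1$. A \emph{point} of $\cP$ is a local $\cO$-homomorphism to the ring of integers of a finite extension inside $\overline\Q_\ell$. We write $e(A)$ for the Hilbert--Samuel multiplicity of a local ring $A$.

\begin{lemma}\label{lem:derivation}
Let $\partial$ be a derivation of a ring, $I$ a $\partial$-stable ideal, and $\fp$ a prime minimal over $I$ whose residue field has characteristic zero. Then $\fp$ is $\partial$-stable.
\end{lemma}
\begin{proof}
The map $a\mapsto\sum_j(\partial^ja\bmod\fp)\,t^j/j!$ is a homomorphism to a domain. Its kernel is a $\partial$-stable prime between $I$ and $\fp$.
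\end{proof}

\begin{proposition}\label{prop:mult}
Let $\cB$ be a graded ring, $r\ge2$, and $\cP=\cB[[x_1,\dots,x_r,Y^+,Y^-]]$. Here the $x_j$ have weight $1$, and $Y^\pm$ is an $m^\pm\times h^\pm$ matrix of variables of weight $0$, with $m^+,h^+\ge r$. Consider column vectors
\[
f^\pm=l^\pm+Y^\pm c^\pm,
\]
where $c_j^+=x_j$ and $l_j^+=0$ for $j\le r$, and all other entries of $l^\pm$ and $c^\pm$ lie in $\cB^{\pm1}$. Let $I\subset\cP^0$ be the weight zero part of the ideal generated by the entries of $f^+$ and $f^-$. Let $\fp\supset I$ be a prime of $\cP^0$, put $A=\cP^0/\fp$, and suppose that
\begin{enumerate}[(a)]
\item $\fp$ vanishes at a point $p$ of $\cP$ with $c^+(p)\ne0$ and $c^-(p)\ne0$;
\item $\dim A\ge\dim\cP-m^+-m^--1$.
\end{enumerate}
Then $e(A)\ge2^r-1$.
\end{proposition}

\begin{proof}
We first normalize $p$. Let $\theta\in(0,1)$ bound the absolute values at $p$ of the elements of the maximal ideal of $\cB[[Y^-]]^0$. Let $\beta_1,\beta_2,\dots$ be the variables of weight $-1$ in $\cB$, ordered so that $\beta:=\beta_1(p)$ has the largest absolute value. By (a), $\beta\ne0$. Multiply the values of the variables of weight $\pm1$ by $t^{\pm1}$, for a suitable $t$ with $|\beta|<|t|\le1$. This gives another point with the same restriction to $\cP^0$, so we may assume that
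\begin{equation}\label{eq:beta}
\theta<|\beta|^4<1.
\end{equation}
Choose entries $c=c^+_{k^+}$ and $b=c^-_{k^-}$ that are nonzero at $p$.

\emph{Step 1: $\fp$ is minimal over $I$.} Write $\cP=\cP_1[[x_1]]$. The weight zero part of $\fm_\cP^{2j}$ lies in $\fm_{\cP^0}^j$. Expanding in powers of $x_1$ shows that the weight zero part of $\cP/\fm_\cP^{2j}$ has length at most that of $\cP_1/\fm_{\cP_1}^{2j}$. Hence $\dim\cP^0\le\dim\cP-1$.

List the elements $bf_i^+$ and $cf_i^-$ of $I$ as $g_1,\dots,g_m$, with $m=m^++m^-$. List the derivations $\partial/\partial Y^+_{ik^+}$ and $\partial/\partial Y^-_{ik^-}$ correspondingly as $\partial_1,\dots,\partial_m$. Then $\partial_ig_i=bc\notin\fp$, and $\partial_ig_j=0$ for $i\ne j$. Let $\fp_m$ be any prime with $I\subset\fp_m\subset\fp$. Successively choose $\fp_{i-1}\subset\fp_i$ minimal over $(g_1,\dots,g_{i-1})$. By Lemma~\ref{lem:derivation}, $\fp_{i-1}$ is $\partial_i$-stable, so it does not contain $g_i$. The chain is therefore strict, and $\dim\cP^0/\fp_m\le\dim\cP-1-m$. By (b), $\fp_m=\fp$.

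\emph{Step 2: $\fp$ vanishes on a whole fibre.} From now on we omit the superscript $+$. Let $\Sigma$ be the set of points of $\cP$ that agree with $p$ on $\cB[[Y^-]]$, at which every $f_i$ vanishes, and at which some $c_k$ does not. It contains $p$. We claim that $\fp$ vanishes on $\Sigma$.

The derivations
\[
b\Big(c_k\frac{\partial}{\partial Y_{ij}}-c_j\frac{\partial}{\partial Y_{ik}}\Big)
\qquad\text{and}\qquad
c_k\frac{\partial}{\partial x_j}-\sum_iY_{ij}\frac{\partial}{\partial Y_{ik}}\quad(j\le r,\ j\ne k)
\]
have weight zero and kill $f^\pm$. By Step 1 and Lemma~\ref{lem:derivation}, they preserve $\fp$. Consider two reversible moves within $\Sigma$:
\begin{enumerate}[(A)]
\item change $Y$, keeping $x$ fixed;
\item change $x_j$ alone, provided that column $j$ of $Y$ is zero and $c_k\ne0$ for some $k\ne j$.
\end{enumerate}
In either case, parametrize the line through the two points so that they correspond to $t=0$ and $t=1$. For $|t|\le1$ it stays in the open unit polydisc. It is an integral curve of a constant $\overline\Q_\ell$-linear combination of the derivations above, of the first kind for (A) and of the second kind for (B). An element of $\fp$ restricts to a power series in $t$ converging for $|t|\le1$. If $\fp$ vanishes at $t=0$, then so do all derivatives of this series, and the series is zero. So both moves preserve the vanishing of $\fp$.

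Fix $x_0$ with $|l_i(p)|<|x_0|<1$ for all $i$. At any point of $\Sigma$, choose $k$ with $|c_k|$ maximal. The equations give $|l_i|<|c_k|$. By (A) we may replace $Y$ by the matrix with $-l/c_k$ in column $k$ and zeros elsewhere. By (B) we may then set $x_j=x_0$ for some $j\in\{1,2\}\setminus\{k\}$, and by (A) move to the matrix supported in column $j$. Repeating this once if needed, we reach $j=1$. Finally, (B) lets us set $x_2=\dots=x_r=0$. Every point of $\Sigma$ is thus joined to one fixed point, which proves the claim.

\emph{Step 3: the tangent cone.} The maximal ideal of $A$ is generated by the $Y_{ij}$, the products $x_j\beta_a$, and generators of the maximal ideal of $\cB[[Y^-]]^0$. Among the last we include the $c_j\beta_1$ with $j>r$. These generators embed the tangent cone $\mathcal C=\mathrm{Spec}(\mathrm{gr}\,A\otimes_\F\Fb)$ in an affine space. Let $\mathcal L$ be the linear subspace parametrized by $(\xi,\eta)\in\Fb^{\,r}\times\Fb^{\,r}$ through
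\[
x_j\beta_a\mapsto\xi_j\cdot\overline{\beta_a(p)/\beta},\qquad Y_{jj}\mapsto\eta_j\qquad(j\le r),
\]
with all other coordinates zero. For $j\le r$, the element $\beta_1f_j=\sum_kY_{jk}\cdot c_k\beta_1$ is a quadratic form in the generators, and it vanishes in $A$. Hence $\xi_j\eta_j=0$ on $\mathcal C\cap\mathcal L$.

Conversely, let $(\xi,\eta)$ satisfy these $r$ equations, with $\xi_k\ne0$ for some $k$. Using Teichm\"uller lifts, define a point of $\Sigma$ by
\[
x_j=\beta[\xi_j],\quad Y_{jj}=\beta^2[\eta_j]\quad(j\le r),\qquad Y_{ik}=-l_i/x_k\quad(i>r),
\]
with all other entries of $Y$ zero. For $i>r$ we have $|Y_{ik}|\le\theta/|\beta|^2<|\beta|^2$, by \eqref{eq:beta}. By Step 2 this is a point of $A$, and all our generators have absolute value at most $|\beta|^2$ there. Dividing the values on $\fm_A^j$ by $\beta^{2j}$ and reducing gives a homomorphism $\mathrm{gr}\,A\to\Fb$. This homomorphism is the point $(\xi,\eta)$ of $\mathcal L$.

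So $\mathcal C\cap\mathcal L$ is contained in a union of $2^r$ coordinate $r$-planes and contains $2^r-1$ of them. It therefore has at least $2^r-1$ irreducible components. By B\'ezout's inequality \cite[Example 8.3.6]{Fulton}, this number is at most the sum of the degrees of the irreducible components of $\mathcal C$. The cone $\mathcal C$ is equidimensional because $A$ is a complete local domain, so that sum is at most $e(A)$.
\end{proof}

\section{Cusp forms with reducible reduction}

In this section and the next two, we assume the hypotheses of Proposition~\ref{prop:main}. Here we produce one cusp form attached to $\chi$, and then the modules to be patched.

Fix an isomorphism $\mathbb C\simeq\overline\Q_\ell$. A cuspidal Hilbert eigenform $\pi$ of parallel weight at least $2$ has an absolutely irreducible representation $\rho_\pi\colon G_F\to\GL_2(\overline\Q_\ell)$ whose Frobenius traces are its Hecke eigenvalues. This representation is potentially semistable at $\ell$, with distinct Hodge--Tate weights determined by the weight. It is compatible with the local Langlands correspondence at every finite place \cite{Carayol,Taylor89,Skinner}.

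Let $B/F$ be the quaternion algebra ramified exactly at infinity, and identify its finite adelic units with $\GL_2(\mathbb A_f)$. Let $U\le\GL_2(\widehat\cO_F)$ be the principal congruence subgroup of level $\fn$.

\begin{lemma}\label{lem:cusp}
There is a cuspidal $\pi_0$ of parallel weight $2$ with $\pi_0^U\ne0$, and a character $\eta$, such that the semisimplified reduction of $\rho_{\pi_0}$ is $\bar\rho:=\diag(\eta\chi,\eta)$.
\end{lemma}

\begin{proof}
We realize the mod $\ell$ theta operator by a Rankin--Cohen bracket. Hilbert forms of level $U_1(\fn)$ are tuples of classical forms indexed by the narrow class group $\Cl^+$, and we work on the principal component. Write $q^\mu=e^{2\pi i\mathrm{Tr}(\mu z)}$.

Let $\vartheta=\sum q^{\langle x,x\rangle/2}$ be the theta series of $\cO_F\otimes A_{\ell-1}^{\oplus8}$, where $A_{\ell-1}$ is the root lattice. It is a form of weight $4(\ell-1)$ and level dividing $4\ell$ for $\mathrm{SL}_2$ \cite{Eichler}. The lattice has an automorphism of order $\ell$ with no nonzero fixed vector, so $\vartheta\equiv1\pmod\ell$. Let $\sum v(\nu)q^\nu$ be the product of the $\vartheta(\varepsilon z)$ over totally positive units $\varepsilon$ modulo squares. This is a form of level $U_1(\fn)$ on the principal component, of some even weight $w$, and it is congruent to $1$ modulo $\ell$.

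The Teichm\"uller lift $\xi$ of $\chi\omega^{1-w}$ is totally even, of conductor dividing $\ell\ff$. There is an Eisenstein series of weight $w$ with coefficients $\sum_{\mathfrak b\mid\mathfrak a}\xi(\mathfrak b)\Nm\mathfrak b^{w-1}$ \cite[Proposition 3.4]{Shimura}. If $E$ is its principal component, then $E(z)-E(\ell z)=\sum a(\mu)q^\mu$ has level $\fn$ and integral coefficients. The bracket
\[
g=\sum_{\mu,\nu}\Nm_{F/\Q}(\mu-\nu)\,a(\mu)\,v(\nu)\,q^{\mu+\nu}
\]
is a cusp form of weight $2w+2$. Extend it by zero to the other components, and put $t=\omega+\omega\chi$. For a squarefree ideal $\mathfrak a$ prime to $\fn$, the coefficient $c(\mathfrak a,g)$ is integral. It reduces to $\prod_{\fp\mid\mathfrak a}t(\Frob_\fp)$ if $\mathfrak a$ is narrowly principal, and it is zero otherwise. Decomposing $g$ into eigenforms, we also have a finite expansion
\[
c(\mathfrak a,g)=\sum_\pi\alpha_\pi\prod_{\fp\mid\mathfrak a}\tr\rho_\pi(\Frob_\fp),\qquad\alpha_\pi\in\overline\Q_\ell.
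\]

On the polynomial ring $\overline\Z_\ell[X_\sigma:\sigma\in G_F]$, consider the homomorphisms
\[
\mathrm{ev}_\pi\colon X_\sigma\mapsto\tr\rho_\pi(\sigma),\qquad
\mathrm{ev}\colon X_\sigma\mapsto t(\sigma)[\sigma]\in\Fb[\Cl^+].
\]
By Chebotarev's theorem and continuity, the functional $\sum\alpha_\pi\mathrm{ev}_\pi$ is integral on every monomial, and its reduction is $\mathrm{ev}$ followed by the coefficient of the identity. This reduction sends $1$ to $1$ and kills both $\bigcap_\pi\ker\mathrm{ev}_\pi$ and $\ker\mathrm{ev}$. These two ideals therefore lie in a common maximal ideal. It follows that $\tr\rho_\pi\equiv\eta't$ for some $\pi$ and some character $\eta'$ of $\Cl^+$.

Transfer $\pi$ to $B^\times$ by Jacquet--Langlands, and view it as a form of level $U$ with values in a lattice in an $\ell$-adic algebraic representation \cite[\S1]{Taylor06}. The group $U$ acts trivially on this lattice modulo $\ell$. Hence the reduced eigenvalues occur in the space of $\Fb$-valued functions on $B^\times\backslash\GL_2(\mathbb A_f)/U$. By the Deligne--Serre lemma, they lift to an eigenform of weight $2$ and level $U$. This form does not factor through the reduced norm, since $\chi\ne\omega^{\pm1}$, so it transfers to a cuspidal $\pi_0$.
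\end{proof}

Choose $\cO$ so large that $\rho_0:=\rho_{\pi_0}$ takes values in $\GL_2(\cO)$ and reduces to $\bar\rho$ itself. This can be arranged by a diagonal conjugation over a ramified extension. Let $M$ be the space of $\cO$-valued functions on $B^\times\backslash\GL_2(\mathbb A_f)/U$ with the central character of $\pi_0$, localized at the maximal ideal attached to $\bar\rho$. Let $d$ be its rank.

For $g\in\GL_2(\mathbb A_f)$, the finite group $(g^{-1}B^\times g\cap U\mathbb A_f^\times)/F^\times$ acts faithfully by conjugation on $M_2(\cO_F\otimes\Z_\ell)$, and trivially modulo $\ell$. It is therefore trivial. Eichler's mass formula now gives
\begin{equation}\label{eq:mass}
d\le[\GL_2(\widehat\cO_F):U]\cdot2^{1-n}|\Cl(F)|\,|\zeta_F(-1)|\le|\Cl(F)|\Disc(F)^{3/2}\Nm\fn^4.
\end{equation}

A \emph{Taylor--Wiles set of level $N$} is a finite set $Q$ of primes $\fq\notin S$ with $\Nm\fq\equiv1\pmod{\ell^N}$ and $\chi(\Frob_\fq)\ne1$. The next lemma is standard (compare \cite[\S2]{Taylor06}). We recall its proof to make clear that it does not use irreducibility of $\bar\rho$.

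\begin{lemma}\label{lem:TW}
Let $Q$ be a Taylor--Wiles set of level $N$, and put $\Delta=(\Z/\ell^N)^Q$. There is an $\cO$-module $M_Q$, on which the operators $T_v$ for $v\notin S\cup Q$ generate a reduced $\cO$-algebra $\T_Q$, with the following properties.
\begin{enumerate}[(i)]
\item Each system of eigenvalues comes from a cuspidal $\pi$ of weight $2$ with $\det\rho_\pi=\det\rho_0$, with semisimplified reduction $\bar\rho$, and with $\pi_v^{U_v}\ne0$ for all finite $v\notin Q$.
\item There is a homomorphism $\cO[\Delta]\to\T_Q$ making $M_Q$ free of rank $d$ over $\cO[\Delta]$.
\item The $\Delta$-coinvariants of $M_Q$ have a quotient isomorphic to $\cO$ on which $\T_Q$ acts by the eigenvalues of $\pi_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $U_0\le U$ be the subgroup that is upper triangular modulo each $\fq\in Q$. Let $U_Q$ be the kernel of the map $U_0\to\Delta$ given by the ratios of the diagonal entries. Since all stabilizers are trivial, the forms of level $U_Q$ with the given central character are free over $\cO[\Delta]$, and their coinvariants are the forms of level $U_0$. Define $M_Q$ by localizing at $\bar\rho$ and, for the Hecke operator at each $\fq\in Q$, at a chosen eigenvalue of $\bar\rho(\Frob_\fq)$. Part (i) holds because $\chi\ne\omega^{\pm1}$.

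The ratio of the eigenvalues of $\bar\rho(\Frob_\fq)$ is not $1$, while $\Nm\fq\equiv1$. So each $\pi_\fq$ that occurs is an irreducible tame principal series, and $\rho_\pi|_{G_\fq}$ is a sum of two residually distinct characters. The localization selects one line in the two-dimensional space of fixed vectors of $\pi_\fq$. Thus the coinvariants have rank $d$ and contain $\pi_0$. The diamond operators act on the selected line through one of the two characters. By Hensel's lemma, the values of that character lie in the algebra generated by the traces, which is $\T_Q$ by Chebotarev's theorem.
\end{proof}

\section{Auxiliary primes and generic cup products}

We now choose the Taylor--Wiles sets. For such a set $Q$, put $\Gamma=G_{F,S\cup Q}$, and choose decomposition groups at the places of $S\cup Q$. All cohomology has coefficients in $\F$. The four characters $\chi^{\pm1}$ and $\chi^{\pm1}\omega$ have no cohomology on $G_\fq$ for $\fq\in Q$. Hence their first cohomology groups are the same for $\Gamma$ as for $G_{F,S}$, and we omit the group from the notation.

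Let $o$ be a $2$-cocycle on $\Gamma$ with values in $\chi^{\pm1}$, given together with cochains $o_v$ for $v\in S$ such that $do_v=o|_{G_v}$. For $\fq\in Q$ there is a cochain $o_\fq$, unique up to a coboundary, with $do_\fq=o|_{G_\fq}$. Given a $1$-cocycle $z$ with values in $\chi^{\mp1}\omega$, write $o\cup z=d\varepsilon$, which is possible since $H^3(\Gamma,\omega)=0$. The Poitou--Tate pairing is
\[
\langle(o,o_v),z\rangle=\sum_{v\in S\cup Q}\inv_v(o_v\cup z-\varepsilon).
\]
It is bilinear and independent of the choices. It depends only on the class of $z$, and on $(o,o_v)$ modulo families of the form $(d\alpha,\ \alpha|_{G_v}+\text{a coboundary})$.

Let $W$ be the space of pairs $\lambda=(\psi,(a_v)_{v\in S})$, where $a_v\in\F$ and $\psi\colon\Gamma\to\F$ is a homomorphism vanishing on $G_v$ for all $v\in S$. For a $1$-cocycle $b$ with values in $\chi^{\pm1}$, put $\lambda\cup b=(\psi\cup b,\ a_vb|_{G_v})$. The rule $b\otimes z\mapsto\langle\lambda\cup b,z\rangle$ defines a linear map
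\begin{equation}\label{eq:cup}
W\to\cE^*,\qquad
\cE:=\big(H^1(\chi)\otimes H^1(\chi^{-1}\omega)\big)\oplus\big(H^1(\chi^{-1})\otimes H^1(\chi\omega)\big).
\end{equation}

\begin{proposition}\label{prop:primes}
There is an integer $s$ such that, for every $N\ge1$, there is a Taylor--Wiles set $Q$ of level $N$ and size $s$ for which $\dim W=s+1$ and \eqref{eq:cup} is surjective. This holds for any choice of decomposition groups at the places of $S$.
\end{proposition}

\begin{proof}
Let $K$ be obtained from $F(\mu_{\ell^N})$ by adjoining the $\ell$-th roots of all $S$-units. Complex conjugation is central in $\Gal(F(\mu_{\ell^N})/F)$ and acts on $\mu_\ell$ by $-1$, so this group has no cohomology with values in $\mu_\ell$. Kummer theory then gives $\Gal(K/F(\mu_{\ell^N}))=\Hom(\cO_{F,S}^\times,\mu_\ell)$, which has dimension $|S|-1$. Since $K/F(\mu_\ell)$ is an $\ell$-extension, $\chi$ is nontrivial on $G_K$. By Chebotarev's theorem there is a Taylor--Wiles set $Q_0$ of level $N$ and size $|S|-1$ such that
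\[
\cO_{F,S}^\times\otimes\F_\ell\to\prod_{\fq\in Q_0}(\cO_F/\fq)^\times\otimes\F_\ell
\]
is bijective.

We take $Q=Q_0\cup Q_1$, where the primes of $Q_1$ split completely in $K$ and satisfy $\chi(\Frob_\fq)\ne1$. Since $\cO_{F,S}$ is principal, class field theory shows that the possible $\psi$ have a basis $\{\psi_\fq\}_{\fq\in Q_1}$, with $\psi_\fq$ ramified exactly at $\fq$. Hence $\dim W=|Q_1|+|S|=|Q|+1$.

It remains to choose $Q_1$ so that every nonzero $T=\sum b_i\otimes z_i\in\cE$ pairs nontrivially with $W$. The element $(0,(a_v))$ pairs with $T$ to give $\sum_va_v\inv_v(\sum b_i\cup z_i)$. So we need only treat the $T$ for which all these local invariants vanish. These form a finite set that does not depend on $N$, and we choose one prime of $Q_1$ for each of them.

Fix such a $T$. As $\cO_{F,S}$ is principal, $H^2(G_{F,S},\omega)$ injects into the sum of the local groups. Thus $\sum b_i\cup z_i=d\phi$ for a cochain $\phi$ on $G_{F,S}$. For $\fq\in Q$, write $b_i|_{G_\fq}=d\gamma_{i,\fq}$. Then $\phi_\fq:=\phi-\sum_i\gamma_{i,\fq}\cup z_i$ is an unramified $1$-cocycle on $G_\fq$. To pair $(\psi,0)$ with $T$, we may use the local cochains $-\psi\cup\gamma_{i,\fq}$ and the single global cochain $\varepsilon=-\psi\cup\phi$. The result is
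\[
\sum_{\fq\in Q}\inv_\fq(\psi\cup\phi_\fq).
\]
For $\psi=\psi_\fq$ only the term at $\fq$ survives, and it is nonzero exactly when $\phi_\fq(\Frob_\fq)\ne0$. Let $\chi_i\in\{\chi,\chi^{-1}\}$ be the character of $b_i$. Then $\phi_\fq(\Frob_\fq)=\Phi(\Frob_\fq)$, where
\[
\Phi(\sigma):=\phi(\sigma)-\sum_i\frac{b_i(\sigma)z_i(\sigma)}{\chi_i(\sigma)-1}.
\]
By Chebotarev's theorem, it suffices to find $\sigma\in G_K$ with $\chi(\sigma)\ne1$ and $\Phi(\sigma)\ne0$.

Put $H=G_K\cap\ker\chi$. The normal subgroup $G_K/H$ of $G_F/H$ has order prime to $\ell$ and acts nontrivially on each of our four characters. So each of the four groups $H^1$ injects into $\Hom(H,\F)$. The four characters are distinct: $\chi\ne\chi^{-1}$, and $\chi^{\pm1}$ are odd while $\chi^{\pm1}\omega$ are even. The four images therefore lie in distinct eigenspaces for conjugation and are linearly independent. It follows that $\sum(b_i\otimes z_i-z_i\otimes b_i)$ is a nonzero function on $H\times H$, say at $(g,h)$. For the commutator $\nu=(gh)^{-1}hg$, the equation for $d\phi$ gives
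\[
\phi(\nu)=\phi(hg)-\phi(gh)=\sum_i\big(b_i(g)z_i(h)-b_i(h)z_i(g)\big)\ne0.
\]
Since $b_i(\nu)=z_i(\nu)=0$, the same equation gives $\Phi(\sigma\nu)=\Phi(\sigma)+\phi(\nu)$ for every $\sigma\in G_K\setminus H$. One of $\sigma$ and $\sigma\nu$ is as required.
\end{proof}

\section{Deformation rings and the proof of Proposition \ref{prop:main}}\label{sec:def}

Put $r=r_S(\chi)-2|S|$. We may assume $r\ge2$, and by \eqref{eq:mass} it suffices to prove that $d\ge2^r-1$. Write
\[
r^\pm=r_S(\chi^{\pm1}),\qquad h^\pm=h^1(\chi^{\pm1}),\qquad m^\pm=h^1(\chi^{\mp1}\omega),\qquad\delta=\delta_S(\chi).
\]
Lemma~\ref{lem:basic}(ii) gives $m^\pm=r^\pm+\delta$. Until \S\ref{ss:patch}, we fix $N$ and a set $Q$ from Proposition~\ref{prop:primes}. All lifts of $\bar\rho$ are required to have determinant $\det\rho_0$.

\subsection{Normalized lifts}

We rigidify lifts as in \cite{Boston}. Every lift of $\bar\rho$ on $\Gamma$ factors through the extension of $\Theta=\bar\rho(\Gamma)$ by the maximal pro-$\ell$ quotient $P$ of $\ker\bar\rho$. By the Schur--Zassenhaus theorem, this extension is $P\rtimes\Theta$. For $v\in S$ we similarly have $P_v\rtimes\Theta_v$, with a splitting that we fix independently of $N$. Conjugating the decomposition groups, we arrange that each $\Theta_v$ maps into $\Theta$.

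Call a lift \emph{normalized} if it is the Teichm\"uller lift of $\bar\rho$ on $\Theta$, or on $\Theta_v$ in the local case. Every lift is conjugate to a normalized one. Let $R'$ and $R_v$ represent the normalized lifts on $\Gamma$ and $G_v$. Their tangent spaces are the first cohomology groups of $\mathrm{ad}^0\bar\rho=\chi\oplus1\oplus\chi^{-1}$.

These rings are topologically generated by the matrix entries of the universal lifts. Give the upper right, diagonal and lower left entries the weights $1$, $0$ and $-1$. Modulo any power of the maximal ideal, the lifts factor through a fixed finite group, and the defining equations are homogeneous. So $R'$ and $R_v$ are graded rings.

Put $R=R'[[w_v:v\in S]]$, with $w_v$ of weight $0$, and $t_v=\diag(1+w_v,1)$. If $\rho$ is the universal lift, the local lifts $t_v\rho|_{G_v}t_v^{-1}$ define a graded map from $R_\loc:=\widehat\bigotimes_{v\in S}R_v$ to $R$. The relative tangent space consists of $W$ and the locally trivial classes in $H^1(\chi^{\pm1})$. Hence there is a graded surjection
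\[
\widetilde\cP:=R_\loc[[x^+_1,\dots,x^+_{r^+},\,x^-_1,\dots,x^-_{r^-},\,u_1,\dots,u_{s+1}]]\to R,
\]
where the variables have weights $1$, $-1$ and $0$, and the $u_i$ give coordinates on $W$. Let $J$ be its kernel and $\fm$ the maximal ideal of $\widetilde\cP$.

Fix, independently of $N$, elements of $R_\loc^{\pm1}$ giving coordinates on $\bigoplus_{v\in S}H^1(G_v,\chi^{\pm1})$. Call an element \emph{standard} if it is a linear combination of those of one sign with Teichm\"uller coefficients. There are finitely many standard elements. Choose new standard coordinates $c_j^\pm$ (for $r^\pm<j\le h^\pm$) and $e_i^\pm$, such that the $e_i^\pm$ vanish on the image of $H^1(\chi^{\pm1})$ and the $c_j^\pm$ are coordinates on that image. There are at most $2|S|$ elements $e_i^+$, by Lemma~\ref{lem:basic}(i).

Put $c_j^\pm=x_j^\pm$ for $j\le r^\pm$. Then $c_1^\pm,\dots,c_{h^\pm}^\pm$ are coordinates on $H^1(\chi^{\pm1})$. By Nakayama's lemma they generate $R^{\pm1}$ over $R^0$.

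\subsection{The relations}

\begin{lemma}\label{lem:relations}
The ideal $J$ contains elements
\[
f_i^\pm=l_i^\pm+\sum_{j=1}^{h^\pm}Y_{ij}^\pm c_j^\pm\qquad(1\le i\le m^\pm),
\]
where the $l_i^\pm$ are standard of weight $\pm1$, $l_i^+=0$ for $i\le r$, and the $Y_{ij}^\pm\in\fm$ have weight zero and linearly independent differentials on $W$.
\end{lemma}

\begin{proof}
Lift $\rho$ to a continuous map $\tilde\rho\colon\Gamma\to\GL_2(\widetilde\cP/\fm J)$ with the prescribed determinant, and lift each $t_v$ to a diagonal matrix. Let $\rho_v$ be the universal lift over $R_v$. The formulas
\[
\tilde\rho(g)\tilde\rho(h)=(1+o(g,h))\tilde\rho(gh),\qquad t_v\tilde\rho(g)t_v^{-1}=(1+o_v(g))\rho_v(g)
\]
define a cocycle $o$ and cochains $o_v$ with $do_v=o|_{G_v}$, with values in $\mathrm{ad}^0\bar\rho\otimes J/\fm J$. Pair their upper right entries with a class $z\in H^1(\chi^{-1}\omega)$. This gives an element of $J/\fm J$ that is linear in $z$ and independent of the lifts. Lift it to $J$, and let $f_z$ be the component of weight one.

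Omit the superscript $+$. Since the $c_j$ generate $R^1$, the ideal $J$ contains elements $e_i+\sum_jE_{ij}c_j$ with $E_{ij}\in\fm$ of weight zero. Subtracting multiples of these that lie in $\fm J$, we bring $f_z$ to the form $l_z+\sum_jY_{zj}c_j$, with $l_z$ a Teichm\"uller combination of the $e_i$. Each $Y_{zj}$ lies in $\fm$, because $f_z$ and $l_z$ vanish on the tangent space of $R$. The residues of the coefficients of $l_z$ are linear in $z$, and $m^+-2|S|\ge r$. So there is a basis $z_1,\dots,z_{m^+}$ with $l_{z_i}=0$ for $i\le r$. We use this basis. Adjusting once more by $\fm J$ and absorbing multiples of the $c_j$ into the $Y_{z_ij}$, we may take each nonzero $l_{z_i}$ to be standard.

To compute the differentials, let $\lambda=(\psi,(a_v))\in W$. Let $b_j$ be the cocycle vanishing on $\Theta$ that is dual to $c_j$. Over $D=\F[\epsilon_0,\epsilon_1]/(\epsilon_0^2,\epsilon_1^2)$, where $\epsilon_i$ has weight $i$, consider
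\[
\tilde\rho=\eta\,(1-\tfrac12\epsilon_0\psi)\begin{pmatrix}\chi(1+\epsilon_0\psi)&\epsilon_1b_j\\0&1\end{pmatrix},\qquad
t_v=\begin{pmatrix}1+\epsilon_0a_v&0\\0&1\end{pmatrix},\qquad
\rho_v=\tilde\rho|_{G_v}.
\]
Each $\rho_v$ is a normalized lift, since $\psi|_{G_v}=0$. Modulo $\epsilon_0\epsilon_1$, the pair $(\tilde\rho,(t_v))$ defines a graded map from $R$ that is compatible with the $\rho_v$. Lift it to a graded map $\tau\colon\widetilde\cP\to D$ given on $R_\loc$ by the $\rho_v$. Then $\tau(J)\subset\F\epsilon_0\epsilon_1$ and $\tau(\fm J)=0$. In particular, neither taking the component of weight one nor subtracting an element of $\fm J$ changes the value of $\tau$ on $J$.

Multiplying the matrices shows that the upper right entries of $(o,o_v)$ for these lifts are $\epsilon_0\epsilon_1(\psi\cup b_j,\ a_vb_j)$. Hence $\tau(f_z)=\epsilon_0\epsilon_1\langle\lambda\cup b_j,z\rangle$. On the other hand, $\tau(l_z)=0$, $\tau(c_j)=\epsilon_1$, and $\tau(c_k)=0$ for $k\ne j$. Therefore
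\[
dY_{zj}(\lambda)=\langle\lambda\cup b_j,z\rangle.
\]
The lower left entries are treated in the same way, with $\lambda$ replaced by $-\lambda$. The independence of all the differentials is now the surjectivity of \eqref{eq:cup}.
\end{proof}

After a graded change of variables, we may therefore take the $Y_{ij}^\pm$ to be among the $u_i$.

\subsection{Local conditions and the Hecke action}

For finite $v\in S$, only finitely many inertial types arise from representations with a $U_v$-fixed vector. Consider the points of $R_v$ that have one of these types and, if $v\mid\ell$, are potentially semistable with the Hodge--Tate weights of $\rho_0$. Let $\bar R_v$ be the quotient of $R_v$ by the ideal of elements vanishing at all these points. It is $\cO$-flat. It is graded, because the set of points is stable under conjugation by $\diag(t,1)$ for all $t\in\overline\Z_\ell^\times$. For real $v$ we have $R_v=\cO$, and we put $\bar R_v=\cO$.

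By the theorem of Kisin \cite{Kisin08}, in the form \cite[Theorem A]{BG}, the ring of \emph{all} lifts with fixed determinant, inertial type and regular Hodge type has relative dimension $3+n_v$ over $\cO$. Here $n_v=[F_v:\Q_\ell]$ if $v\mid\ell$, and $n_v=0$ otherwise. If $\chi|_{G_v}=1$, every lift is normalized. If not, every lift is uniquely the conjugate of a normalized lift by a matrix $\left(\begin{smallmatrix}1&\alpha\\\alpha'&1\end{smallmatrix}\right)$ reducing to the identity. So $\bar R_v$ has relative dimension at most $3+n_v$ in the first case and at most $1+n_v$ in the second.

Since $\sum n_v=n$ is the number of real places, $\bar R_\loc:=\widehat\bigotimes\bar R_v$ has dimension at most $1+|S|+2\delta$. Put $\cP=\widetilde\cP\otimes_{R_\loc}\bar R_\loc$. Using $m^\pm=r^\pm+\delta$, we find
\begin{equation}\label{eq:dim}
\dim\cP\le m^++m^-+s+|S|+2.
\end{equation}
Let $I\subset\cP^0$ be the weight zero part of the ideal generated by the $f_i^\pm$.

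\begin{lemma}\label{lem:action}
There is a surjection $\cP^0/I\to\T_Q[[w_v:v\in S]]$ compatible with the representations $\rho_\pi$.
\end{lemma}
\begin{proof}
Let $\pi$ occur in $M_Q$. Then $\rho_\pi$ factors through $P\rtimes\Theta$. Write it as $(\rho_{ij})$ in a basis where $\Theta$ acts by the Teichm\"uller lift. The idempotents of $\cO[\Theta]$ express $\rho_{11}(g)$ and $\rho_{22}(g)$ as linear combinations of traces, with coefficients in $\cO$ independent of $\pi$. So these entries are given by elements of $\T_Q$, and they lift $\eta\chi(g)$ and $\eta(g)$. It follows that
\[
\rho_{12}(g)\rho_{21}(h)=\rho_{11}(gh)-\rho_{11}(g)\rho_{11}(h)
\]
is given by an element of the maximal ideal of $\T_Q$. After a diagonal conjugation, $\rho_\pi$ is thus a normalized lift, and it defines a point of $R'$.

The elements just listed generate $(R')^0$ topologically, so these points together give a surjection $(R')^0\to\T_Q$. We obtain a surjection $\widetilde\cP^0\to\T_Q[[w_v]]$. For each $\pi$ and each specialization of the $w_v$, the local lifts satisfy the conditions defining $\bar R_v$, by Lemma~\ref{lem:TW}(i) and local--global compatibility. Hence the map factors through $\cP^0/I$.
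\end{proof}

\subsection{Patching}\label{ss:patch}

We now let $N$ vary. There are finitely many standard elements, so along a subsequence the ring $\cP$ and the elements $c_j^\pm$, $l_i^\pm$ and $f_i^\pm$ do not depend on $N$. Put
\[
\Lambda=\cO[[y_1,\dots,y_s,\ w_v:v\in S]],\qquad
\mathfrak a_N=\big((1+y_i)^{\ell^N}-1\big)_i\subset\fm_\Lambda^N,
\]
so that $\Lambda/\mathfrak a_N=\cO[\Delta][[w_v]]$. Choose a basis of $M_Q$ over $\cO[\Delta]$. Lemmas \ref{lem:TW} and \ref{lem:action} then provide:
\begin{itemize}
\item a continuous $\cO$-algebra map $\alpha_N\colon\cP^0/I\to M_d(\Lambda/\mathfrak a_N)$;
\item a local $\cO$-algebra map $\iota_N\colon\Lambda\to\cP^0$ such that $\alpha_N\iota_N$ is the scalar action;
\item the point $p_N\colon\cP\to\cO$ given by $w_v=0$ and a normalized conjugate of $\rho_0$;
\item a primitive row vector in $\cO^d$ that is an eigenvector of $\alpha_N(g)\bmod(y_i,w_v)$ with eigenvalue $g(p_N)$, for every $g\in\cP^0$.
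\end{itemize}
Modulo any fixed power of the maximal ideals, there are finitely many possibilities for these data. Passing to a convergent subsequence, we obtain $\alpha\colon\cP^0/I\to M_d(\Lambda)$, a map $\iota$, a point $p$ and an eigenvector with the same properties.

The image of $\alpha$ is a commutative $\Lambda$-subalgebra of $M_d(\Lambda)$, so it is finite and torsion free over $\Lambda$. Because of the eigenvector, $p|_{\cP^0}$ factors through it. Let $A=\cP^0/\fp$ be its quotient by a minimal prime vanishing at $p$. Then $A$ is a domain, finite over its subring $\Lambda$, and with residue field $\F$. Its fraction field occurs as a composition factor of the faithful module $(\mathrm{Frac}\,\Lambda)^d$, so $A$ has rank at most $d$ over $\Lambda$. Consequently
\[
\dim A=s+|S|+1,\qquad e(A)\le e(\fm_\Lambda A;A)=\mathrm{rank}_\Lambda A\le d.
\]

We apply Proposition~\ref{prop:mult}, placing in $\cB$ all variables other than $x_1^+,\dots,x_r^+$ and the $Y^\pm_{ij}$. Hypothesis (b) follows from \eqref{eq:dim}. For (a), note that some product $\sigma$ of commutators in $G_F$ has $\tr\rho_0(\sigma)\ne2$. Otherwise the commutator subgroup would act unipotently, and $\rho_0$ would not be absolutely irreducible. Modulo the ideal generated by the $c_j^+(p_N)$, the representation $\rho_0$ is triangular. So this ideal contains the fixed nonzero number $\tr\rho_0(\sigma)-2$, for every $N$. In the limit, $c^+(p)\ne0$, and likewise $c^-(p)\ne0$.

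We conclude that $2^r-1\le e(A)\le d$. This proves Proposition~\ref{prop:main}, and with it Theorem~\ref{thm:coh}. \qed

\section{The proofs of Theorems \ref{thm:odd}, \ref{thm:super} and \ref{thm:ram}}

We count homomorphisms by climbing a chief series with crossed homomorphisms, as in \cite{Alb1}.

\begin{proof}[Proof of Theorem~\ref{thm:ram}]
Let $S$ be the set of places of $k$ dividing $|G|\fr\infty$, and write $\mathcal R=\log\Nm\fr$. Let $F/k$ be a subextension of degree $t$ of one of the fields being counted, and let $S_F$ be the set of places above $S$. Ramification away from $|G|$ is tame. Hence $\log|\Disc(F)|$ and $|S_F|$ are both $O(t\mathcal R)+O_{k,G}(1)$. The same holds for $\log\Nm\ff$, where $\ff$ is the conductor of any character of $G_F$ cut out by that field.

Fix a chief series $1=N_0\le N_1\le\dots\le G$. Suppose that a surjection $G_{k,S}\to G/N_i$, coming from one of our extensions, has been chosen. It makes $M=N_i/N_{i-1}$ an irreducible $\F_\ell[G_{k,S}]$-module, for some prime $\ell$. The number of its lifts to $G/N_{i-1}$ is at most $|Z^1(G_{k,S},M)|\le|M|\cdot|H^1(G_{k,S},M)|$.

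Suppose $\ell=2$. The stabilizer of a nonzero linear form on $M$ cuts out a field $F$ of degree less than $|M|$ over $k$, and $M$ embeds in $\Ind_{G_F}^{G_k}\F_2$. By Shapiro's lemma and Kummer theory, $|H^1(G_{k,S},M)|\ll_G2^{|S_F|}|\Cl(F)|$. So its logarithm is $O(|M|\mathcal R)+O_{k,G}(1)$.

Suppose $\ell$ is odd, and put $m=m(M)$. Then $M\otimes\Fb$ is a sum of $(\dim M)/m$ irreducible representations $V$ of dimension $m$. If $V$ is a power of $\omega$, Lemma~\ref{lem:basic}(i) gives $h^1(G_{k,S},V)\le2|S|+O_{k,G}(1)$. Otherwise take $F$ and $\chi$ from Lemma~\ref{lem:passage}. Since the extension is scalar at infinity, $F$ is totally real and $\chi$ is totally even or totally odd. Shapiro's lemma and Theorem~\ref{thm:coh} give
\[
h^1(G_{k,S},V)\le[F:k]+h^1(G_{F,S_F},\chi)\le O(m^{13/2}\mathcal R)+O_{k,G}(1).
\]
Summing over $V$, we get $\log|H^1(G_{k,S},M)|\le O(m^{11/2}\log|M|\cdot\mathcal R)+O_{k,G}(1)$. Multiplying the bounds over the chief series proves the theorem.
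\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:odd} and \ref{thm:super}]
Let $\fr$ be the product of the primes of $k$ that ramify in $K\in\mathcal F_k(X;G)$. Then $\Nm\fr\le X^{2/|G|}$, which leaves $O_k(X^{2/|G|})$ choices for $\fr$. By Theorem~\ref{thm:ram}, for solvable $G$ the number of $K$ that are scalar at infinity is $O_{k,G}(X^{(2+2C\kappa(G))/|G|})$.

If $|G|$ is odd, then $G$ is solvable by the Feit--Thompson theorem, and every $G$-extension of $k$ is totally real. Each $m(M)$ is at most $\log_3|G|$, so $\kappa(G)\le(\log|G|)^{13/2}$.

If $G$ is supersolvable, its chief factors have prime order, so $\kappa(G)\le3\log|G|$. Over $\Q$ there is a single conjugacy class of complex conjugations, and it acts on each chief factor by a sign. So every $G$-extension of $\Q$ is scalar at infinity.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:prime}]
By Galois's theorem, the group of the normal closure is a subgroup of $\F_p\rtimes\F_p^\times$, so it is supersolvable of order less than $p^2$. Each nontrivial element fixes at most one point, so each ramified prime divides the discriminant at least $(p-1)/2$ times. Apply Theorem~\ref{thm:ram} to each squarefree integer up to $X^{2/(p-1)}$.
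\end{proof}

\end{document}
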